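\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Area{\mathrm{Area}}
\def\supp{\operatorname{supp}}
\def\dv{\operatorname{div}}
\def\capa{\operatorname{cap}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\title{Compactness for 3-manifolds with scalar curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that closed $3$-manifolds with scalar curvature bounded below, bounded volume and no small nonseparating surfaces are precompact away from their collapsed parts. The limits are rectifiable and have Euclidean tangent cones almost everywhere. Under a uniform isoperimetric inequality, it suffices to remove domains of arbitrarily small volume and boundary area. No almost rigidity is assumed.
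\end{abstract}

\tableofcontents

\section{Introduction}

Consider an asymptotically flat $3$-manifold with nonnegative scalar curvature. If it almost attains equality in the positive mass theorem or in the Penrose inequality, then after a suitable excision it is close to Euclidean space or to a Schwarzschild manifold. These are the stability theorems of Dong--Song \cite{DS} and Dong \cite{Dong}. See \cite{WZ} for the positive mass theorem in higher dimensions. In each of them the limit is known in advance, and the coordinates in which it is recognized come from the smallness of a mass.

The question behind these results is whether a lower bound on scalar curvature gives compactness when nothing is small. A conjecture of Gromov and Sormani \cite{Gromov, Sormani} concerns closed $3$-manifolds with nonnegative scalar curvature, bounded volume and diameter, and a positive lower bound on the areas of closed minimal surfaces. It predicts subsequential convergence, in the volume preserving intrinsic flat sense, to a space with Euclidean tangent cones almost everywhere and with nonnegative scalar curvature in a generalized sense. Positive results are known for symmetric metrics \cite{PTW,TW} and within one conformal class \cite{ATW}. Lee--Naber--Neumayer \cite{LNN} obtain rectifiable limits when the entropy is almost Euclidean. The drawstrings of Kazaras--Xu \cite{KX} show that tiny regions can change distances completely, which makes excision natural here as well.

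In this paper we prove a compactness theorem, modulo excision, for general metrics. Let $\mathcal M(\Lambda,V,A)$ be the class of closed connected oriented smooth Riemannian $3$-manifolds $(M,g)$ such that
\begin{itemize}
\item the scalar curvature satisfies $R\ge-\Lambda$, and the volume satisfies $|M|\le V$;
\item every closed connected two-sided embedded surface that does not separate $M$ has area at least $A$.
\end{itemize}
Here $\Lambda\geq0$ and $V,A>0$. The second condition is vacuous when $b_1(M)=0$, for example on $S^3$. By area minimization in homology, it also holds if all closed minimal surfaces have area at least $A$. So these classes contain the manifolds in the Gromov--Sormani conjecture.

Give each compact domain $N_i\subset M_i$ its induced length metric, volume measure and orientation. We say that $N_i$ \emph{converges regularly} if it converges, in both the measured Gromov--Hausdorff and the volume preserving intrinsic flat sense, to a compact length space $(X,d,\mathcal H^3)$ which is countably $3$-rectifiable and whose measured tangent cone at $\mathcal H^3$-almost every point is Euclidean $\R^3$.

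\begin{thm}\label{thm-iso}
Let $(M_i,g_i)\in\mathcal M(\Lambda,1,A)$ have volume $1$. Suppose that for some $I>0$,
\begin{equation}\label{iso}
\Area(\partial E)\ge I\min\{|E|,|M_i\setminus E|\}^{2/3}
\end{equation}
for all $i$ and all smooth domains $E\subset M_i$. Then for every $\eps>0$, after passing to a subsequence, there are connected compact domains $N_i\subset M_i$ with $C^1$ boundary such that
\[
\Area(\partial N_i)\le\eps,\qquad |M_i\setminus N_i|\le\eps,
\]
and $N_i$ converges regularly.
\end{thm}

There is also a theorem with no noncollapsing hypothesis. For a compact set $E\subset M$, put
\[
\capa(E):=\inf\left\{\int_M|\nabla\varphi|^2+\varphi^2:\ \varphi\text{ Lipschitz},\ \varphi\ge1\text{ on }E\right\}.
\]
We call $E$ \emph{$\eps$-collapsed} if $\capa(E)<\eps|E|^{1/3}$. Such a set has volume less than $\eps^{3/2}$, and its capacity is much smaller than that of a Euclidean ball of the same volume. Pieces of thin wells, thin sheets and small bubbles behind narrow necks are typical examples.

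\begin{thm}\label{thm-general}
Let $(M_i,g_i)\in\mathcal M(\Lambda,V,A)$ and $\eps>0$. After passing to a subsequence, there are compact domains $N_i\subset M_i$ with $C^1$ boundary and $\sup_i\Area(\partial N_i)<\infty$ such that:
\begin{enumerate}
\item the number of components of $N_i$ is independent of $i$ (possibly zero), and, suitably labelled, each component converges regularly;
\item except for a set of volume at most $\eps$, $M_i\setminus N_i$ is covered by countably many pairwise disjoint $\eps$-collapsed sets.
\end{enumerate}
\end{thm}

Both results come from a regularity theorem for a single manifold. It says that a lower bound on scalar curvature controls the metric in $W^{1,2}$ on almost all of the noncollapsed part.

\begin{defn}
An \emph{$L$-chart} is a pair $(\beta,v)$. Here $\beta:M\to[0,1]$ is Lipschitz, and $v$ is a smooth $\R^3$-valued map defined near $\supp\beta$ that restricts to an orientation preserving embedding of $\{\beta>0\}$ into the unit ball. We require that the matrix $\mathsf g=(\langle\nabla v^a,\nabla v^b\rangle)$ have eigenvalues in $[\frac12,2]$ on $\supp\beta$, and that
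\[
\int_M|\nabla\beta|^2+\int_{\supp\beta}|\nabla^2v|^2\le L .
\]
\end{defn}

\begin{thm}\label{thm-atlas}
For every $\eps>0$ there is $L=L(\eps,\Lambda,V,A)$ with the following property. Each $(M,g)\in\mathcal M(\Lambda,V,A)$ has a family of at most $L$ $L$-charts $(\beta_j,v_j)$ and countably many pairwise disjoint $\eps$-collapsed sets $E_l$ such that
\[
\Big|M\setminus\Big(\bigcup_j\{\beta_j\ge1/L\}\cup\bigcup_lE_l\Big)\Big|<\eps .
\]
\end{thm}

We know of no earlier result of this kind that does not assume symmetry, a fixed conformal class, a further curvature bound or almost rigidity.

Theorems \ref{thm-general} and \ref{thm-atlas} also apply in the asymptotically flat setting, whatever the masses are. Take metrics on $\R^3$ with $R\ge0$ that are uniformly asymptotically flat outside a fixed ball of bounded volume. Capping off the ends at a fixed radius gives metrics on $S^3$ in one class $\mathcal M(\Lambda,V,A)$.

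We do not prove the Gromov--Sormani conjecture as originally stated. Our limits are taken after excision and may depend on $\eps$, and we make no assertion about their generalized scalar curvature.

\subsection*{Outline of the proof}
Let $G_x$ be the Green's function of $-\Delta+1$ with pole $x$. As in \cite{Bray,Dong}, we use a Green's function as a conformal factor. For any two points $x,y$, a multiple $h$ of $G_x/G_y$ is harmonic for a multiple of $G_y^4g$. Stern's level set inequality \cite{Stern,BKKS} gives
\[
\int_{\{h=t\}}|\nabla h|^2\le(4\pi+\text{error})\,t^2,\qquad
\int_{\{t<h<2t\}}\frac{|\nabla^2h|^2}{|\nabla h|}\le Ct,
\]
and the errors are summable over all scales (Proposition \ref{prop-hess}). This is a version for closed manifolds of the estimates of Munteanu--Wang \cite{MW} and Agostiniani--Mazzieri--Oronzio \cite{AMO}, with the Hessian term retained as in \cite[Section 4]{Dong}.

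The Hessian bound is not small, so it gives no coordinates directly. However, a function with Hessian bounded in $L^2$ looks affine at a typical point on a much smaller scale. Suppose that $k$ independent functions of this kind are present at $x$. If $k\le2$, we show that the function $h$ with pole $x$ supplies a new direction. If $k=3$, the sharp constant $4\pi$ rules out multiple sheets, and we obtain a chart (Proposition \ref{prop-blowup}).

Each such step raises the number of known directions, or produces charts, on a set of definite volume. So the process stops after a bounded number of steps. This iteration is modelled on the energy increment proof of Szemer\'edi's regularity lemma and on the choice of maximal independent families in \cite{Cheeger}.

Finally, following the idea of \cite{DS}, we cut out the sets where the metric coefficients oscillate, and compare distances using straight segments.

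\section{Preliminaries}

\subsection{Notations}
We write $|E|$ for volume, $P(E)$ for perimeter, and $P(E;U)$ for perimeter inside an open set $U$. For a domain $N$, the induced length metric is $\hat d$ and its balls are $\hat B(z,r)$. Euclidean balls centered at the origin are $B_r$.

In Sections \ref{sec-green}, \ref{sec-hess} and \ref{sec-charts} we fix $(M,g)\in\mathcal M(\Lambda,V,A)$. There $C,c>0$ depend only on $\Lambda,V,A,\eps$, and a subscript indicates further dependence. The Hessian of a smooth function $h$ vanishes almost everywhere on its critical set, and we set $|\nabla^2h|^2/|\nabla h|=0$ on that set.

\subsection{Stern's inequality}
Let $u$ be a proper harmonic function on an oriented Riemannian $3$-manifold without boundary. Let $n(s)$ be the number of components of a regular level set $\{u=s\}$. Then for $0\le\theta\in C_c^\infty(\R)$,
\begin{equation}\label{stern}
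\frac12\int\theta(u)\left(\frac{|\nabla^2u|^2}{|\nabla u|}+R|\nabla u|\right)\le\int\theta''(u)|\nabla u|^3+4\pi\int_\R\theta(s)n(s)\,ds .
\end{equation}
This is the inequality of \cite{Stern,BKKS} with a weight. Along regular level sets, with Gauss curvature $K$, one has
\[
2|\nabla u|\,\Delta|\nabla u|=|\nabla^2u|^2+(R-2K)|\nabla u|^2 .
\]
Multiply by $\theta(u)/(2|\nabla u|)$, integrate, and use $\Delta\theta(u)=\theta''(u)|\nabla u|^2$ together with the coarea and Gauss--Bonnet formulas. Critical values are handled by regularizing $|\nabla u|$ exactly as in those papers.

\subsection{Results from geometric measure theory}
We use three known facts.
\begin{itemize}
\item[(G1)] Let $O$ be an open set with smooth boundary in a closed Riemannian $3$-manifold. A minimizer of $P(D)+\lambda|D|$ among sets $D\supset O$ can be represented by an open set with $C^1$ boundary \cite[Theorem 1.3]{HI}.
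\item[(G2)] Integral currents supported in a fixed compact subset of $\ell^\infty$, with bounded mass and boundary mass, subconverge weakly to an integral current \cite{AK}. The convergence also holds in the flat distance \cite{Wenger}.
\item[(G3)] A countably $3$-rectifiable metric space with finite $\mathcal H^3$ measure has $\mathcal H^3$-density one almost everywhere \cite{Kirchheim}.
\end{itemize}

\section{Capacity and Green's function}\label{sec-green}

Let $G(x,z)=G_x(z)$ be the positive symmetric kernel with
\[
(-\Delta+1)G_x=4\pi\delta_x .
\]
Near $x$, the function $G_x$ and its gradient are asymptotic to $1/d(x,\cdot)$ and its gradient. Integrating $\Delta\log G_x+|\nabla\log G_x|^2=1$ over $M\setminus\{x\}$ gives
\begin{equation}\label{logG}
\int_M|\nabla\log G_x|^2=|M|\le V .
\end{equation}

\begin{lem}\label{lem-cap}
Suppose that the Borel set $S\subset M$ has no $\eps$-collapsed compact subset. Then for every $z\in M$ and all $t,\rho>0$,
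\begin{gather}
|S\cap\{G_z>t\}|\le Ct^{-3},\label{weakL3}\\
\int_SG_z^2\le C,\qquad \int_S\min\{(\rho G_z)^2,(\rho G_z)^4\}\le C\rho^3.\label{moments}
\end{gather}
\end{lem}

\begin{proof}
Put $\varphi=\min\{G_z/t,1\}$. Testing the equation for $G_z$ with $\varphi$ gives $\int|\nabla\varphi|^2+\varphi^2\le4\pi/t$. So every compact $E\subset S\cap\{G_z>t\}$ satisfies $\eps|E|^{1/3}\le\capa(E)\le4\pi/t$. This proves \eqref{weakL3}. Integrating in $t$ and using $|S|\le V$ gives \eqref{moments}.
\end{proof}

The pole $z$ need not lie in $S$. By the symmetry of $G$, we can therefore use these bounds to average over poles in $S$.

\section{Integral estimate for the ratio of two Green's functions}\label{sec-hess}

Fix distinct points $x,y\in M$. On $M\setminus\{x,y\}$ define
\begin{equation}\label{def-h}
\hat g:=\Big(\frac{G_y}{G_y(x)}\Big)^4g,\qquad h:=G_y(x)\frac{G_x}{G_y}.
\end{equation}
The function $h$ is a proper map onto $(0,\infty)$. Put
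\[
D_x(t):=\int_M\min\{h/t,\,t/h\}\,|\nabla\log h|_g\,dV_g .
\]
By \eqref{logG}, $\int|\nabla\log h|_g\,dV_g\le2V$. Hence
\begin{equation}\label{D}
\sum_{l\in\mathbb Z}D_x(e^lt)\le C,\qquad D_x(t)\le\max\{t/t',t'/t\}\,D_x(t').
\end{equation}

\begin{prop}\label{prop-hess}
With respect to $\hat g$, the function $h$ is harmonic, and for almost every $t>0$,
\begin{gather}
\int_{\{h=t\}}|\nabla h|=4\pi,\qquad
\int_{\{h=t\}}|\nabla h|^2\le\big(4\pi+C_0D_x(t)\big)t^2,\label{grad}\\
\int_{\{t<h<2t\}}\frac{|\nabla^2h|^2}{|\nabla h|}\le Ct,\label{hess}
\end{gather}
where $C_0=\frac12(\Lambda+8)+4\pi/A$.
\end{prop}

\begin{proof}
Put $u=\log h$ and $\tilde g=h^2\hat g$. Then $\tilde g=U^4g$ with $U^2=G_xG_y/G(x,y)$. The vector field
\[
U^2\nabla u=\Big(\frac{G_y}{G_y(x)}\Big)^2\nabla h=\frac{G_y\nabla G_x-G_x\nabla G_y}{G(x,y)}
\]
is $g$-divergence free and has flux $4\pi$ into $x$. Thus $u$ is $\tilde g$-harmonic, $h$ is $\hat g$-harmonic, and both have flux $4\pi$ through their level sets.

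The equations for $\log G_x$ and $\log G_y$ give $\Delta U/U=1-\frac14|\nabla u|^2$. Therefore
\begin{equation}\label{Rtilde}
R_{\tilde g}=U^{-4}\big(R_g-8+2|\nabla u|_g^2\big).
\end{equation}

For a regular value $s$, let $a(s)$ be the $g$-area of $\{u=s\}$, and put $w(s)=\int_{\{u=s\}}|\nabla u|^2$. The latter integral is conformally invariant. The asymptotics at the poles show that $|\nabla u|_{\tilde g}$ is bounded on the given manifold, so $w$ is bounded. By the coarea formula, $a$ is integrable and
\[
\int_\R e^{-|s-s'|}a(s')\,ds'=D_x(e^s).
\]

By the maximum principle, $\{u>s\}\cup\{x\}$ and $\{u<s\}\cup\{y\}$ are connected. So if $\{u=s\}$ is disconnected, none of its components separates $M$. It follows that
\[
n(s)\le1+a(s)/A .
\]
Apply \eqref{stern} in the metric $\tilde g$. Using \eqref{Rtilde} and $dA_{\tilde g}=U^4dA_g$, we obtain
\begin{equation}\label{weakODE}
\frac12\int\theta(u)\frac{|\tilde\nabla^2u|_{\tilde g}^2}{|\nabla u|_{\tilde g}}\,dV_{\tilde g}+\int_\R(\theta-\theta'')\,w\le\int_\R\theta\,(4\pi+C_0a).
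\end{equation}

For $0\le\varphi\in C_c^\infty(\R)$, take $\theta=\frac12e^{-|\cdot|}*\varphi$. This choice is justified by a cutoff, since $\theta$ and its derivatives decay exponentially and $w$ is bounded. We have $\theta-\theta''=\varphi$ and $\int\theta=\int\varphi$. Since $\varphi$ is arbitrary, $w(s)\le4\pi+C_0D_x(e^s)$ almost everywhere. This is \eqref{grad}.

Next take $\varphi$ of integral one supported in $[\log t,\log2t]$. Then \eqref{weakODE} bounds the integral of $|\tilde\nabla^2u|^2/|\nabla u|$ over $\{t<h<2t\}$ by $C$. For a fixed covariant $2$-tensor $T$, the integral $\int|T|^2/|du|$ is conformally invariant, and
\[
h^{-1}\hat\nabla^2h=\tilde\nabla^2u+3\,du\otimes du-|du|_{\hat g}^2\,\hat g .
\]
Together with $w\le C$, this gives \eqref{hess}.
\end{proof}

These estimates keep their form under the rescaling $(\hat g,h)\mapsto(\rho^{-2}\hat g,\rho h)$, with $D_x(t)$ replaced by $D_x(t/\rho)$.

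\section{Harmonic functions and almost parallel gradients}

We isolate the situation that occurs after rescaling at a typical point.

\begin{defn}\label{def-conf}
Let $K\ge1$, $0<\delta<\frac1{10}$ and $0\le k\le3$. A \emph{$(K,\delta)$-configuration of rank $k$} consists of an oriented Riemannian $3$-manifold without boundary, a proper harmonic map $h$ onto $(0,\infty)$, a locally Lipschitz function $\eta$ with values in $[0,1]$, and smooth functions $v^1,\dots,v^k$ defined near $\supp\eta$. With $\Omega_\sigma:=\{\sigma<h<1/\sigma\}$, we require the following.
\begin{itemize}
\item[(C1)] For almost every $t$, $\int_{\{h=t\}}|\nabla h|=4\pi$ and $\int_{\{t<h<2t\}}|\nabla^2h|^2/|\nabla h|\le Kt$. For almost every $t\in(\delta,1/\delta)$, $\int_{\{h=t\}}|\nabla h|^2\le(4\pi+\delta)t^2$.
\item[(C2)] $|\Omega_\sigma\cap\supp\eta|\le K\sigma^{-4}$ for all $0<\sigma<1$.
\item[(C3)] $|\langle\nabla v^a,\nabla v^b\rangle-\delta_{ab}|\le\delta$ on $\supp\eta$, and
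\[
\int_{\Omega_\delta}(1-\eta)|\nabla h|^2+|\nabla\eta|^2+1_{\supp\eta}|\nabla^2v|^2\le\delta .
\]
\end{itemize}
On $\supp\eta$, let $Z$ be the component of $\nabla h$ orthogonal to $\nabla v^1,\dots,\nabla v^k$.
\end{defn}

\begin{prop}\label{prop-blowup}
For every $K$ there is $\delta>0$ such that every $(K,\delta)$-configuration of rank $k$ has the following property.
\begin{enumerate}
\item If $k\le2$, the set $\Omega_\delta\cap\{\eta\ge\frac12,\ |\nabla h|\le1/\delta,\ |Z|\ge\delta\}$ has volume at least $\delta$.
\item If $k=3$, there is a Lipschitz function $\beta$ with values in $[0,1]$ and compact support in $\Omega_\delta\cap\supp\eta$ such that $v$ embeds $\{\beta>0\}$ into a ball of radius $2$, and
\[
\int|\nabla\beta|^2\le1/\delta,\qquad|\{\beta\ge\delta\}|\ge\delta .
\]
\end{enumerate}
\end{prop}

The rest of this section is the proof. Suppose there is a sequence of counterexamples with the same $k$ and with $\delta\to0$. We omit the index. Write $\phi=|\nabla h|$ and $H=\nabla^2h$. The letter $\theta$ denotes a fixed function in $C_c^\infty(0,\infty)$; inside integrals over the manifold it is evaluated at $h$.

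All norms below are taken on $\Omega_\sigma\cap\supp\eta$ for fixed $\sigma$. On this set the volume, $\int\phi^3$ and $\int|H|^2/\phi$ remain bounded. In particular, $H/(1+\phi)^{1/2}$ is bounded in $L^2$.

Orthonormalize the $\nabla v^a$ to get $e_1,\dots,e_k$. If $k=2$, also put $e_3=e_1\times e_2$. By (C3),
\[
\omega:=|\nabla\eta|+\sum_a|\nabla e_a|\longrightarrow0\quad\text{in }L^2 .
\]

\subsection{A new direction}
Let $k\le2$. The failure of (1), together with (C3) and the $L^3$ bound on $\phi$, shows that $Z\to0$ in measure. Hence
\begin{equation}\label{Zsmall}
Z\to0\quad\text{in }L^2 .
\end{equation}
On the other hand, $\int_{\Omega_{1/2}}\eta\phi^2\to6\pi$. This is already a contradiction if $k=0$.

For $k=1,2$, put $s_0=(\pi/16K)^{1/2}$. We will find a continuous function $F$ on $[0,\infty)$ with
\[
0\le F(s)\le Cs^{1/4},\qquad \inf_{s\ge s_0}F(s)>0,
\]
such that
\begin{equation}\label{convex}
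\liminf\int\eta\,\theta''F(\phi)\,\phi^2\ge0\qquad\text{for all }\theta\ge0 .
\end{equation}

Let us first see why this is impossible. The pushforward of $\eta F(\phi)\phi^2\,dV$ by $h$ has density at most
\[
C\int_{\{h=t\}}\phi^{5/4}\le Ct^{1/2},\qquad \delta<t<1/\delta,
\]
by (C1) and H\"older's inequality. Along a subsequence the densities converge weakly to a function $\mathcal I$ with $0\le\mathcal I(t)\le Ct^{1/2}$. By \eqref{convex}, $\mathcal I$ is convex. A convex function on $(0,\infty)$ with these bounds is nonincreasing and tends to $0$ at $0$, so $\mathcal I\equiv0$. But by (C2), the set $\{\phi<s_0\}$ contributes at most $\pi$ to $\int_{\Omega_{1/2}}\eta\phi^2$. Therefore $\int_{1/2}^2\mathcal I>0$, a contradiction.

\medskip
\noindent\emph{The case $k=1$.}
Choose a smooth $F\geq0$ that is $0$ near $0$ and $1$ on $[s_0,\infty)$. Put
\[
\Psi(s)=sF'(s),\qquad Y=F(\phi)\nabla h+\Psi(\phi)Z,\qquad \nu=\nabla h/\phi .
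\]
Since $\dv Z=-H(e_1,e_1)+O(\omega\phi)$,
\[
\dv Y=\Psi(\phi)\big(H(\nu,\nu)-H(e_1,e_1)+O(\omega\phi)\big)+\Psi'(\phi)H(\nu,Z).
\]
We have $|\nu\otimes\nu-e_1\otimes e_1|\le C|Z|/\phi$, and $\Psi$ has compact support in $(0,\infty)$. So \eqref{Zsmall} gives $\dv Y\to0$ in $L^1$. Also $|Y|\le C\phi$ and $\langle Y,\nabla h\rangle=F\phi^2+\Psi|Z|^2$. Integrating $\dv(\eta\theta Y)$ yields $\int\eta\theta'F\phi^2\to0$ for every $\theta$. Replacing $\theta$ by $\theta'$ gives \eqref{convex}.

\medskip
\noindent\emph{The case $k=2$.}
Since $\Delta h=0$, the field $[e_a,\nabla h]+(\dv e_a)\nabla h$ is divergence free. It equals $He_a+O(\omega\phi)$. Hence, for Lipschitz $\varphi$ with compact support in $\supp\eta$,
\begin{equation}\label{almostharm}
\Big|\int\langle He_a,\nabla\varphi\rangle\Big|\le C\int\omega\phi|\nabla\varphi|,\qquad a=1,2,3.
\end{equation}
Put $\xi_a=\langle\nabla h,e_a\rangle$. Then $\nabla\xi_a=He_a+O(\omega\phi)$, and $\xi_3\to0$ in $L^2$.

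We first claim that for $\theta\geq0$ and every $\ell>0$,
\begin{equation}\label{He3}
\int_{\{\phi<\ell\}}\eta\theta\,|He_3|^2\to0 .
\end{equation}
Let $\tau(s)=\max\{-\ell,\min\{s,\ell\}\}$ and $n>\ell+2$. Let $\zeta$ equal $1$ on $[0,n]$ and $0$ on $[n^2,\infty)$, with $|\zeta'(s)|\le1/(s\log n)$. Use $\varphi=\eta\theta\zeta(\phi)\tau(\xi_3)$ and $a=3$ in \eqref{almostharm}.

For fixed $n$, both $H$ and $\nabla\varphi$ are bounded in $L^2$ on $\{\phi\le n^2\}$. So the right side of \eqref{almostharm} tends to zero. The term containing $\nabla(\eta\theta)$ also tends to zero, because $\omega$ and $\tau(\xi_3)$ tend to zero in $L^2$. What remains is
\[
\int\eta\theta\zeta(\phi)\tau'(\xi_3)|He_3|^2\le\frac{\ell}{\log n}\int\theta\frac{|H|^2}{\phi}+o(1).
\]
Letting $\delta\to0$ and then $n\to\infty$ proves \eqref{He3}.

Now take $F(s)=\log(1+s^2)$, and put $F_a=2\xi_a/(1+\phi^2)$. Use $\varphi_a=\eta\theta F_a$ in \eqref{almostharm} and sum over $a$. The right side tends to zero, since
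\[
\phi|\nabla\varphi_a|\le C\Big(\omega+\phi+\frac{|H|}{1+\phi}\Big)
\]
is bounded in $L^2$. On the left side,
\[
\sum_aF_aHe_a=\nabla F(\phi),\qquad
\sum_a\langle He_a,\nabla F_a\rangle=\mathcal B+O\Big(\frac{\omega|H|}{1+\phi}\Big),
\]
where
\[
\mathcal B=\frac{2|H|^2}{1+\phi^2}-\frac{4|H\nabla h|^2}{(1+\phi^2)^2}.
\]
We integrate the term $\eta\theta'\langle\nabla F(\phi),\nabla h\rangle$ by parts. The terms containing $\nabla\eta$ tend to zero, because $\nabla F(\phi)$ and $\phi F(\phi)$ are bounded in $L^2$. This gives
\begin{equation}\label{bochner}
\int\eta\theta''F(\phi)\phi^2=\int\eta\theta\,\mathcal B+o(1).
\end{equation}

Order the eigenvalues of $H$ so that $|\lambda_1|\ge|\lambda_2|\ge|\lambda_3|$. Their sum is zero, and $|\lambda_3|\le|He_3|$. Thus
\[
\mathcal B\ge\frac{2(|H|^2-2\lambda_1^2)}{1+\phi^2}=-\frac{4\lambda_2\lambda_3}{1+\phi^2}\ge-\frac{4|H||He_3|}{1+\phi^2}.
\]
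Integrate the last expression against $\eta\theta$. On $\{\phi<\ell\}$ the integral tends to zero by \eqref{He3}. On $\{\phi\ge\ell\}$ it is at least $-C/\ell$. Since $\ell$ is arbitrary, \eqref{bochner} implies \eqref{convex}. This proves (1).

\subsection{A single sheet}
Let $k=3$. Let $\mathcal S$ be the sharp constant in $\mathcal S\|b\|_6^2\le\int|\nabla b|^2$ on $\R^3$. For the radial function $p\mapsto\theta(1/|p|)$, the Dirichlet energy and the integral of the sixth power are
\[
\mathcal E=4\pi\int\theta'(t)^2\,dt,\qquad \mathcal N=4\pi\int\theta(t)^6t^{-4}\,dt .
\]
By truncating the radial extremal function near $0$ and infinity, fix a nonzero $\theta$ with $0\le\theta\le1$ and $\mathcal E\le1.1\,\mathcal S\mathcal N^{1/3}$.

Put $\beta_0=\eta\theta(h)$. By (C1) and (C3), $\int|\nabla\beta_0|^2\le\mathcal E+o(1)$. The same conditions and H\"older's inequality give
\[
\mathcal N-o(1)=\int\eta^2\theta^6h^{-4}\phi^2\le\Big(\int\theta^6h^{-6}\phi^3\Big)^{2/3}\Big(\int\beta_0^6\Big)^{1/3}
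\le(\mathcal N+o(1))^{2/3}\Big(\int\beta_0^6\Big)^{1/3}.
\]
So $\int\beta_0^6\ge\mathcal N-o(1)$.

For $p\in\R^3$, list the positive values of $\beta_0$ on $v^{-1}(p)$, with multiplicity, as $b_1(p)\ge b_2(p)\ge\cdots$, and continue the list with zeros. The map $v$ is a local diffeomorphism near the compact set $\supp\beta_0$. So locally the $b_l$ are obtained by sorting finitely many Lipschitz functions. They are therefore Lipschitz with compact support, and
\[
\sum_l\int|\nabla b_l|^2\le\mathcal E+o(1),\qquad\sum_l\int b_l^6\ge\mathcal N-o(1).
\]
Put $n_l=\mathcal N^{-1/3}\|b_l\|_6^2$. The Sobolev inequality gives $\sum n_l\le1.1+o(1)$, while
\[
1-o(1)\le\sum n_l^3\le n_1^2\sum n_l .
\]
Eventually $n_1\ge0.95$ and $n_2\le0.16$. Thus $b=b_1-b_2$ satisfies $\|b\|_6\ge\frac12\mathcal N^{1/6}$. By (C2), $b$ is also bounded in $W^{1,2}(\R^3)$.

Summing the Sobolev inequality over the cubes $Q$ of the unit lattice gives
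\[
\int b^6\le C\|b\|_{W^{1,2}}^2\sup_Q\|b\|_{L^6(Q)}^4 .
\]
So there is a cube $Q$ in which $b\ge c$ on a set of measure at least $c$, with $c>0$ independent of $\delta$. Let $\chi$ be a standard cutoff equal to $1$ on $Q$ and supported in a ball of radius $2$. Define
\[
\beta=(\chi\circ v)\,(\beta_0-b_2\circ v)_+ ,
\]
extended by zero. Each fiber of $v$ contains at most one point where $\beta>0$, and at such a point $\beta=(\chi b)\circ v$. Hence $\beta$ satisfies (2) for small $\delta$. This contradiction completes the proof of Proposition \ref{prop-blowup}. \qed

\section{Construction of the charts}\label{sec-charts}

An \emph{$L$-pair} $(\psi,f)$ consists of a Lipschitz function $\psi:M\to[0,1]$ and a smooth function $f$ defined near $\supp\psi$, such that
\[
|\nabla f|\le L\ \text{ on }\supp\psi,\qquad\int_M|\nabla\psi|^2+\int_{\supp\psi}|\nabla^2f|^2\le L .
\]
An \emph{$L$-system} $\mathcal F$ is a family of at most $L$ $L$-pairs $(\psi_a,f_a)$ and at most $L$ $L$-charts $(\beta_j,v_j)$. Put $Y_a=\psi_a\nabla f_a$, and define
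\[
Q_0=1,\qquad Q_k=\max|Y_{a_1}\wedge\dots\wedge Y_{a_k}|\quad(1\le k\le3),\qquad Q_4=\max_j\beta_j .
\]
An empty maximum is zero. We measure progress by
\[
\Phi(\mathcal F,L):=\sum_{k=1}^4\int_M\min\{1,LQ_k\}\in[0,4V].
\]
Each integrand is nondecreasing when $\mathcal F$ or $L$ is enlarged.

\begin{prop}\label{prop-increment}
There is $c_*>0$, independent of $L$, and for each $L\geq1$ there is $L'=L'(L,\eps,\Lambda,V,A)\geq L$, with the following property. Let $S$ be a Borel set with no $\eps$-collapsed compact subset, and let $\mathcal F$ be an $L$-system. If $S':=S\cap\{Q_4<1/(4L)\}$ has volume at least $\eps$, then there is an $L'$-system $\mathcal F'\supset\mathcal F$ with
\[
\Phi(\mathcal F',L')\ge\Phi(\mathcal F,L)+c_* .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a scale and a set of typical points.}
Fix $y\in M$. Let $\mathcal Q$ be the finite family of functions
\[
\log G_y,\quad\psi_a,\quad\langle Y_a,Y_b\rangle,\quad\det(Y_a,Y_b,Y_c),\quad\beta_j .
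\]
Define the measure
\[
\mathfrak m=\Big(\sum_{q\in\mathcal Q}|\nabla q|^2+\sum_a1_{\supp\psi_a}|\nabla^2f_a|^2\Big)dV .
\]
By \eqref{logG}, $\mathfrak m(M)\le C_L$. For any $\rho>0$, Fubini's theorem, \eqref{moments} and Markov's inequality show that
\begin{equation}\label{typical}
\int G_x^2\,d\mathfrak m\le C_L,\qquad\int_M\min\{(\rho G_x)^2,(\rho G_x)^4\}\le C_1\rho^3
\end{equation}
for all $x\in S$ outside a set of volume $\eps/4$. The constant $C_1$ is independent of $L$ and $\rho$.

Let $K\ge1$ be larger than $32C_1$ and than the constant in \eqref{hess}. Let $\delta$ be given by Proposition \ref{prop-blowup}. Thus $\delta$ is independent of $L$. We will choose $\rho_0>0$ small in terms of $L$ and $\delta$.

Integrate the first inequality of \eqref{D} over $x\in S$. For $J$ large in terms of $\delta$, one of the scales $\rho=e^{-l}\rho_0$, $0\le l\le J$, satisfies
\begin{equation}\label{goodscale}
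C_0D_x(1/\rho)\le\delta^2
\end{equation}
for all $x\in S$ outside a set of volume $\eps/4$. Fix this $\rho$. Call $x\in S'\setminus\{y\}$ \emph{typical} if \eqref{typical} and \eqref{goodscale} hold. The typical points have volume at least $\eps/2$.

\medskip
\emph{Step 2: a configuration at each typical point.}
Let $x$ be typical, and let $k\le3$ be the largest index with $Q_k(x)\ge1/(4L)$. Then $Q_{k+1}(x)<1/(4L)$; for $k=3$ this holds because $x\in S'$. Relabel the pairs so that $Y_1,\dots,Y_k$ realize $Q_k(x)$. Then $\psi_a(x)\ge1/(4L^{k+1})$ for $a\le k$.

Choose linear combinations $v^1,\dots,v^k$ of $f_1,\dots,f_k$ whose gradients are orthonormal at $x$, and positively oriented if $k=3$. Their coefficients are bounded by $C_L$. Put
\[
\eta=\Big(1-\rho^{-1/4}\sum_{q\in\mathcal Q}|q-q(x)|\Big)_+ .
\]
This function is Lipschitz, equals $1$ at $x$, and vanishes near $y$.

On $\supp\eta$, each $q\in\mathcal Q$ is within $\rho^{1/4}$ of $q(x)$. Let $\hat g$ and $h$ be as in \eqref{def-h}. If $\rho_0$ is small, the following hold on $\supp\eta$:
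\begin{itemize}
\item $\hat g=(1+O(\rho^{1/4}))g$ and $h=(1+O(\rho^{1/4}))G_x$;
\item $\psi_a>0$ for $a\le k$, and $|\langle\nabla v^a,\nabla v^b\rangle-\delta_{ab}|\le C_L\rho^{1/4}$;
\item $v$ preserves orientation if $k=3$;
\item the wedge products satisfy
\begin{equation}\label{wedge}
|Y_1\wedge\dots\wedge Y_k|\ge\frac1{8L},\qquad Q_{k+1}\le\frac1{2L},
\end{equation}
where an empty wedge product has norm one.
\end{itemize}

We claim that
\[
\bar g=\rho^{-2}\hat g,\qquad\bar h=\rho h,\qquad\eta,\qquad\bar v=v/\rho
\]
form a $(K,\delta)$-configuration on $M\setminus\{x,y\}$. Condition (C1) follows from Proposition \ref{prop-hess}, \eqref{D} and \eqref{goodscale}. Condition (C2) follows from the second inequality in \eqref{typical}.

For (C3), the first inequality in \eqref{typical} gives
\begin{equation}\label{tail}
\mathfrak m(\supp\eta\cap\{h>t\})\le C_Lt^{-2}.
\end{equation}
We have $|\nabla\eta|^2dV\le C_L\rho^{-1/2}\mathfrak m$. The Hessians of $v$ for $g$ and $\hat g$ differ by $O(|\nabla\log G_y|)$. So in the metric $\bar g$,
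\[
\int_{\{\bar h>\delta\}}|\nabla\eta|^2+1_{\supp\eta}|\nabla^2\bar v|^2\le C_L\rho^{-3/2}(\delta/\rho)^{-2}=C_L\delta^{-2}\rho^{1/2}.
\]

Next work in the metric $\hat g$. There $\int_{\{t<h<2t\}}|\nabla h|^2=4\pi t$, and $\eta(x)=1$. For a regular value $t$, the divergence theorem, a dyadic decomposition and \eqref{tail} give
\begin{align*}
\int_{\{h=t\}}(1-\eta)|\nabla h|&\le\int_{\{h>t\}}|\nabla\eta||\nabla h|\\
&\le C_L\sum_{l\ge0}\big(\rho^{-1/2}(2^lt)^{-2}\big)^{1/2}(2^lt)^{1/2}\le C_L\rho^{-1/4}t^{-1/2}.
\end{align*}
For $t\ge\delta/\rho$, this is at most $C_L\delta^{-1/2}\rho^{1/4}$. The left side is invariant under the rescaling. Integrating over $\delta<\bar h<1/\delta$ proves (C3) for small $\rho_0$.

\medskip
\emph{Step 3: a new pair or chart.}
Apply Proposition \ref{prop-blowup}.

If $k\le2$, let $T_x$ be the set in part (1), and put
\[
f=\rho\bar h,\qquad\psi=\eta\,\theta(\bar h)\,\zeta(|\nabla\bar h|_{\bar g}).
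\]
Here $\theta$ is a cutoff equal to $1$ on $[\delta,1/\delta]$ and supported in $(\delta/2,2/\delta)$. The cutoff $\zeta$ equals $1$ on $[0,1/\delta]$ and vanishes beyond $2/\delta$. The scale $\rho$ is bounded below in terms of $L$. So \eqref{hess}, \eqref{logG} and the bound on $\mathfrak m$ show that $(\psi,f)$ is a $C_L$-pair. By \eqref{wedge},
\[
|Y_1\wedge\dots\wedge Y_k\wedge\psi\nabla f|\ge\frac{\delta}{32L}\quad\text{on }T_x .
\]

If $k=3$, let $\beta$ be the function in part (2), and put $T_x=\{\beta\ge\delta\}$. After a translation of $v$, the pair $(\beta,v)$ is a $C_L$-chart.

In both cases,
\begin{equation}\label{Tx}
|T_x|\ge\tfrac12\delta\rho^3,\qquad T_x\subset\supp\eta\cap\{G_x>\delta/(2\rho)\}.
\end{equation}
Add the new pair or chart to $\mathcal F$, and take $L'\ge32L/\delta$. Then at each point of $T_x$, the $(k+1)$-st integrand of $\Phi$ rises from at most $\frac12$ to $1$.

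\medskip
\emph{Step 4: covering.}
Choose typical points $x_1,x_2,\dots$ successively, so that at least half of the volume of $T_{x_n}$ lies outside the previous sets. By \eqref{Tx}, this process stops after at most $4V/(\delta\rho^3)$ steps. Let $T=\bigcup_nT_{x_n}$.

By maximality, every typical $x$ satisfies
\[
|T\cap\{G_x>\delta/(2\rho)\}|\ge\tfrac14\delta\rho^3 .
\]
Integrate in $x$, and use the symmetry of $G$ and \eqref{weakL3}:
\[
\frac{\eps\delta\rho^3}{8}\le\int_T|S\cap\{G_z>\delta/(2\rho)\}|\,dz\le C\delta^{-3}\rho^3|T| .
\]
Thus $|T|\ge c\delta^4$, a bound independent of $L$. Add to $\mathcal F$ the pairs and charts belonging to the points $x_n$. The result is an $L'$-system with $L'$ bounded in terms of $L$, and $\Phi$ has increased by at least $|T|/2$.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{thm-atlas}]
Choose a maximal family of pairwise disjoint $\eps$-collapsed compact sets. Each has positive volume, so the family is countable. The complement $S$ of its union has no $\eps$-collapsed compact subset.

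Start with the empty system and $L=1$, and apply Proposition \ref{prop-increment} repeatedly. Since $\Phi\le4V$, the process stops after at most $4V/c_*$ steps. At that point $L$ is bounded in terms of $\eps,\Lambda,V,A$, and $|S\cap\{Q_4<1/(4L)\}|<\eps$. Replacing $L$ by four times this bound proves the theorem.
\end{proof}

We now consider a sequence $M_i$ with $|M_i|\le V$, carrying charts $(\beta_{ij},v_{ij})$, $j=1,2,\dots$. We assume that the $j$-th chart is an $L_j$-chart for every $i$. Empty charts are allowed. Let $\mathsf g_{ij}$ be the corresponding matrices. We drop the indices when they are fixed.

\begin{lem}\label{lem-excise}
For every $\kappa>0$ there are Lipschitz functions $\Xi_i\ge0$ on $M_i$ with $\|\Xi_i\|_{W^{1,1}}\le\kappa$ and with the following property. For all $j$ and $\tau>0$ there is $C_{j,\tau}$ such that, for all large $i$, some $C_{j,\tau}$-Lipschitz map $\mathbf c$ on $\R^3$ satisfies
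\begin{equation}\label{quasi}
|(\beta,\beta\mathsf g)-\mathbf c\circ v|\le\tau\qquad\text{on }\{\Xi_i\le1\}\cap\{\beta\ge\tau\}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathbf b_{ij}=(\beta,\beta\mathsf g)\circ v^{-1}$ on $v(\{\beta>0\})$, extended by zero to $\R^3$. This map is Lipschitz, and its $L^\infty$ and $W^{1,2}$ norms are at most $C_j$. Let $\mathbf c_{ijm}$ be its mollification at a scale $\sigma_{jm}$ independent of $i$. Then $\|\mathbf b_{ij}-\mathbf c_{ijm}\|_2\le C_j\sigma_{jm}$. By the Cauchy--Schwarz inequality, the function
\[
\Xi_{ijm}=\beta_{ij}\cdot|\mathbf b_{ij}-\mathbf c_{ijm}|^2\circ v_{ij}
\]
has $W^{1,1}$ norm at most $C_j\sigma_{jm}$. Choose the scales so small that $\Xi_i=\sum_{j,m\le i}m^3\,\Xi_{ijm}$ has norm at most $\kappa$. Then \eqref{quasi} holds with $\mathbf c=\mathbf c_{ijm}$ for any fixed $m\ge1/\tau$.
\end{proof}

\begin{lem}\label{lem-hull}
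Let $O\subset M$ be open with smooth boundary, and let $\lambda\ge1$. Suppose that
\begin{equation}\label{absiso}
|E|^{2/3}\le C_*\big(P(E)+|E|\big)\qquad\text{for all }E\subset M\setminus O\text{ of finite perimeter}.
\end{equation}
Then there is a compact domain $N\subset M\setminus O$ with $C^1$ boundary such that
\[
\Area(\partial N)+\lambda|M\setminus(N\cup O)|\le P(O)
\]
and
\begin{equation}\label{growth}
|\hat B(z,r)|\ge cr^3\qquad(z\in N,\ r\le r_0),
\end{equation}
where $c,r_0>0$ depend only on $C_*$ and $\lambda$.
\end{lem}

\begin{proof}
Let $D$ minimize $P(D)+\lambda|D|$ among sets containing $O$. Choose the representative given by (G1), and put $N=M\setminus D$. Comparison with $O$ gives the first inequality.

For $E\subset N$, comparison with $D\cup E$ gives
\[
\mathcal H^2(\partial^*E\cap\partial N)\le P(E;N^\circ)+\lambda|E| .
\]
Hence $P(E)\le2P(E;N^\circ)+\lambda|E|$. By \eqref{absiso}, $P(E;N^\circ)\ge c|E|^{2/3}$ whenever $|E|$ is below a constant depending on $C_*$ and $\lambda$. Apply this to the balls $\hat B(z,r)$ and integrate in $r$ to get \eqref{growth}.
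\end{proof}

\begin{prop}\label{prop-limit}
Let $N_i\subset\{\Xi_i\le1\}$ be nonempty connected compact domains with $C^1$ boundary of bounded area, satisfying \eqref{growth} uniformly. Suppose that for every $m$ there are $J_m$ and $c_m>0$ with
\begin{equation}\label{cover}
\big|N_i\cap\{\max_{j\le J_m}\beta_{ij}<c_m\}\big|\le1/m\qquad\text{for all }i.
\end{equation}
Then a subsequence of $N_i$ converges regularly.
\end{prop}

\begin{proof}
\emph{Step 1: limits of the charts.}
By \eqref{growth} and the volume bound, a subsequence converges in the measured Gromov--Hausdorff sense to a compact length space $(X,d,\mu)$. All its balls of radius $r\le r_0$ have measure at least $cr^3$. We may assume that the area measures of $\partial N_i$ converge to a finite measure $\mu_\partial$ on $X$.

Consider a path of length $\ell$ in $N_i$. On a subarc lying in $\{\beta\ge\tau\}$, \eqref{quasi} bounds the oscillation of $(\beta,\beta\mathsf g)$ by $2\tau+2C_{j,\tau}\ell$. Where $\beta<\tau$, this map has size at most $C\tau$. So for each $j$, the maps $(\beta_{ij},\beta_{ij}\mathsf g_{ij})$ are equicontinuous on $(N_i,\hat d)$.

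After passing to a subsequence, $\beta_{ij}$ converges uniformly to a continuous function $\beta_j$ on $X$. On the open set $X_j=\{\beta_j>0\}$, the maps $v_{ij}$ and $\mathsf g_{ij}$ converge locally uniformly to a locally Lipschitz map $v_j$ and a continuous matrix $\mathsf g_j$. By \eqref{cover}, $\mu(X\setminus\bigcup_jX_j)=0$.

Since the $v_{ij}$ are injective with $\mathsf g_{ij}$ bounded above and below, $\mu(B(z,r))\le Cr^3$ for $z\in X_j$ and small $r$. The standard density theorems give $c\mathcal H^3\le\mu\le C\mathcal H^3$. They also show that $\mu$-almost every $\bar z\in X_j$ satisfies
\begin{equation}\label{density}
\mu_\partial(B(\bar z,r))=O(r^3)\qquad\text{as }r\to0 .
\end{equation}

\medskip
\emph{Step 2: tangent cones.}
Fix such a point $\bar z$, and choose $z_i\in N_i$ converging to it. Compose $v_{ij}$ with a fixed orientation preserving affine map, so that $v_j(\bar z)=0$ and $\mathsf g_j(\bar z)$ is the identity. Below, $o(\cdot)$ refers to letting first $i\to\infty$ and then $r\to0$.

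On $\hat B(z_i,20r)$ we have $\beta>0$, and $dv$ distorts lengths by a factor $1+o(1)$. Let
\[
\Gamma=v\big(\partial N_i\cap\hat B(z_i,10r)\big).
\]
By \eqref{density}, $\mathcal H^2(\Gamma)\le Cr^3$ for large $i$.

For a fixed vector $w$, the set of $p$ such that $[p,p+w]$ meets $\Gamma$ has volume at most $C|w|\mathcal H^2(\Gamma)$. Therefore
\begin{equation}\label{segments}
\big|\{(p,p')\in B_{3r}\times B_{3r}:[p,p']\cap\Gamma\ne\emptyset\}\big|\le Cr^7 .
\end{equation}

Suppose that $z\in\hat B(z_i,2r)$, that $p'\in B_{3r}$, and that $[v(z),p']$ avoids $\Gamma$. Then the segment lifts through $v$ to a path in $N_i$ starting at $z$. Indeed, the lift has length at most $7r$, so it stays where $v$ is a local diffeomorphism, and it cannot reach $\partial N_i$. If $p'=v(z')$ with $\beta(z')>0$, injectivity shows that the lift ends at $z'$.

Now let $z,z'\in\hat B(z_i,r)$, and put $s=r^{8/7}$. By \eqref{growth}, the images of $\hat B(z,s)$ and $\hat B(z',s)$ each have volume at least $cs^3$. Since $s^6\gg r^7$, \eqref{segments} shows that some segment between these images avoids $\Gamma$. Its lift gives
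\[
\hat d(z,z')\le|v(z)-v(z')|+o(r).
\]
The reverse inequality, up to $o(r)$, follows from the bound on $dv$.

Also by \eqref{segments}, all points of $B_r$ outside a set of volume $Cr^7/s^3=o(r^3)$ are joined to $v(\hat B(z_i,s))$ by a segment avoiding $\Gamma$. Thus the symmetric difference of $v(\hat B(z_i,r))$ and $B_r$ has volume $o(r^3)$.

Letting $i\to\infty$, we see that $v_j$ is an $o(r)$-Gromov--Hausdorff approximation from $B(\bar z,r)$ to $B_r$. It carries $\mu$ to Lebesgue measure up to an error $o(r^3)$. So the measured tangent cone at $\bar z$ is Euclidean.

In particular, in the original normalization, $d(\bar z,z)\le3|v_j(\bar z)-v_j(z)|$ for all $z$ in some ball about $\bar z$. Sort the points $\bar z$ by the radius of that ball. This shows that almost all of $X$ is a countable union of sets on which some $v_j$ is bilipschitz. Hence $X$ is countably $3$-rectifiable. Since $\mu$ has density one almost everywhere, (G3) gives $\mu=\mathcal H^3$.

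\medskip
\emph{Step 3: intrinsic flat convergence.}
Realize the Gromov--Hausdorff convergence inside a compact subset of $\ell^\infty$. By (G2), the currents $T_i=[\![N_i]\!]$ subconverge weakly and in the flat distance to an integral current $T$. Lower semicontinuity of mass gives $\|T\|\le\mu$.

Fix $\bar z\in X_j$ and normalize $v$ as in Step 2. On $\hat B(z_i,2r)$ the components of $v_{ij}$ are $(1+o(1))$-Lipschitz. Extend them to $\ell^\infty$ with the same Lipschitz constants. Since $v_{ij}$ preserves orientation,
\[
T_i(\varphi\,dv_{ij}^1\wedge dv_{ij}^2\wedge dv_{ij}^3)\ge(1-o(1))\int_{N_i}\varphi
\]
for every Lipschitz $\varphi\ge0$ supported within distance $r$ of $\bar z$.

The extensions subconverge uniformly on the compact set, and the $T_i$ have bounded mass and boundary mass. So this inequality passes to the limit \cite[Proposition 5.1]{AK}. It gives $\|T\|\ge(1-o(1))\mu$ near $\bar z$. As $\bar z$ and $r$ are arbitrary, $\|T\|=\mu$.

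This measure has positive lower density at every point of $X$. Therefore $(X,d,T)$ is the intrinsic flat limit in the sense of \cite{SW}, and its mass is $\lim|N_i|$.
\end{proof}

We need one elementary consequence of smoothing, Sard's theorem and the coarea formula. For every Lipschitz function $\Upsilon\geq0$ on $M$ there is an open set $O$ with smooth boundary such that
\begin{equation}\label{level}
\{\Upsilon\ge1\}\subset O\subset\{\Upsilon>\tfrac14\},\qquad P(O)\le4\int|\nabla\Upsilon| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-iso}]
Condition \eqref{iso} implies \eqref{absiso} for all sets, with $C_*$ depending only on $I$. It also implies the Sobolev inequality $\|\varphi\|_6^2\le C_I\int|\nabla\varphi|^2+\varphi^2$. So for large $m$, no $M_i$ contains a $(1/m)$-collapsed set.

Apply Theorem \ref{thm-atlas} with $1/m$ in place of $\eps$ for all such $m$, and list the resulting charts in one sequence. Then \eqref{cover} holds for any subsets of the $M_i$.

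Let $\Xi_i$ be given by Lemma \ref{lem-excise}, and let $O_i$ be given by \eqref{level} with $\Upsilon=\Xi_i$. Lemma \ref{lem-hull} with $\lambda=1$ gives domains $N_i\subset\{\Xi_i\le1\}$ satisfying \eqref{growth} and
\[
\Area(\partial N_i)+|M_i\setminus N_i|\le P(O_i)+|O_i|\le4\kappa .
\]
Each component of $N_i$ has volume at least $cr_0^3$, which depends only on $I$, and perimeter at most $4\kappa$. If $\kappa\le\eps/4$ is small enough, \eqref{iso} forces each component to have volume greater than $\frac12$. So $N_i$ is connected, and Proposition \ref{prop-limit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
Apply Theorem \ref{thm-atlas} with $\eps/2$. This gives at most $L$ charts on each $M_i$. Put $\Theta_i=\max_j\beta_{ij}$. Take $\Xi_i$ from Lemma \ref{lem-excise} with $\kappa=\eps/16$, and take $O_i$ from \eqref{level} with
\[
\Upsilon=\Xi_i+(2-2L\Theta_i)_+ .
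\]
Then $P(O_i)\le C$ with $C$ independent of $i$, and
\[
M_i\setminus O_i\subset\{\Xi_i<1\}\cap\{\Theta_i>1/(2L)\},\qquad|O_i\cap\{\Theta_i\ge1/L\}|\le\eps/4 .
\]

We check \eqref{absiso} for large $i$. Fix one of the charts and put $\tau=1/(20L)$. Let $\mathbf c^0$ be the first component of the map in \eqref{quasi}. Choose a smooth $\zeta:[0,1]\to[0,1]$ equal to $0$ on $[0,\tau]$ and to $1$ on $[2\tau,1]$. Define
\[
\chi=\zeta(\beta)\,\min\{1,(\mathbf c^0\circ v-3\tau)_+\}.
\]
On $\{\Xi_i\le1\}$, the second factor vanishes wherever $\tau\le\beta\le2\tau$. So $|\nabla\chi|\le C$ almost everywhere on this set. Moreover $\chi\ge6\tau$ on $\{\Xi_i\le1\}\cap\{\beta\ge1/(2L)\}$.

For $E\subset M_i\setminus O_i$, apply the Euclidean Sobolev inequality for functions of bounded variation to $(\chi1_E)\circ v^{-1}$. This gives
\[
|E\cap\{\beta\ge1/(2L)\}|^{2/3}\le C\big(P(E)+|E|\big).
\]
Summing over the charts proves \eqref{absiso} with a uniform constant.

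Now apply Lemma \ref{lem-hull} with a fixed $\lambda\geq1$ so large that $P(O_i)\le\lambda\eps/4$ for all $i$. The resulting domains $N_i$ have bounded boundary area and contain all but volume $\eps/2$ of $\{\Theta_i\ge1/L\}$. Together with Theorem \ref{thm-atlas}, this proves (2).

By \eqref{growth}, the number of components of $N_i$ is bounded, so it is constant along a subsequence. Condition \eqref{cover} holds because $\Theta_i>1/(2L)$ on $N_i$. Applying Proposition \ref{prop-limit} to each component proves (1).
\end{proof}

\end{document}
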